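\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,left=30mm,right=30mm,top=35mm,bottom=35mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\DeclareMathOperator{\Capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Hn}{\mathcal H^{N-1}}

\title[Isocapacitary stability with constants of optimal order]{The quantitative isocapacitary inequality\\ with constants of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q20, 31B15, 49Q10}
\keywords{Isocapacitary inequality, isoperimetric inequality, Fraenkel asymmetry, dimensional dependence}

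\begin{document}

\begin{abstract}
We determine, up to absolute factors, the best constants in the sharp quantitative isocapacitary inequalities. For all $1<p<N$, the normalized $p$-capacitary deficit of a set in $\R^N$ is at least $c\,p(N-p)N^{-2}$ times the square of its Fraenkel asymmetry, where $c$ is an explicit number. For the capacity relative to a ball of radius $R$ we find the optimal joint dependence on $N$, $R$ and $p\in(1,\infty)$. The main new ingredient is the quantitative isoperimetric inequality with a constant of the optimal order $1/N$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Fix $N\ge2$, $1<p<\infty$ and $R>1$. We write $B_r(y)$ for the open ball of radius $r$ and center $y$ in $\R^N$, and we put $B_r=B_r(0)$ and $\omega_N=|B_1|$. The \emph{relative $p$-capacity} of a compact set $K\subset B_R$ is
\[
\Capa_{p,R}(K)=\inf\Bigl\{\int|\nabla u|^p\,dx:\ u\in C_c^\infty(B_R),\ u\ge1\text{ on }K\Bigr\}.
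\]
When $p<N$ one can take $R=\infty$, which gives the \emph{absolute $p$-capacity} $\Capa_p(K)$. The capacity of a measurable set is the supremum of the capacities of its compact subsets. This is the smallest of the customary extensions, so our lower bounds hold for the others as well. With the notation
\[
k=\frac{N-1}{p-1},\qquad Z_R=\int_1^R\rho^{-k}\,d\rho,\qquad Y_R=\int_1^R\rho^{k}\,d\rho,
\]
one has $\Capa_{p,R}(B_1)=N\omega_NZ_R^{1-p}$. The \emph{isocapacitary inequalities} say that the deficits
\[
D_{p,R}(\Omega)=\frac{\Capa_{p,R}(\Omega)}{\Capa_{p,R}(B_1)}-1,\qquad D_p(\Omega)=\frac{\Capa_p(\Omega)}{\Capa_p(B_1)}-1
\]
are nonnegative whenever $|\Omega|=|B_1|$. Their stability is measured by the following quantity.

\begin{defin}
If $|\Omega|=|B_r|$, the \emph{Fraenkel asymmetry} of $\Omega$ is
\[
\A(\Omega)=\inf_{y\in\R^N}\frac{|\Omega\Delta B_r(y)|}{|B_r|}\in[0,2].
\]
\end{defin}

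Hall, Hayman and Weitsman \cite{HHW} conjectured that $D_2$ controls $\A^2$. Fusco, Maggi and Pratelli \cite{FMP09} showed that $D_p$ controls $\A^{2+p}$, and the conjecture was settled by De Philippis, Marini and Mukoseeva.

\begin{theorem}[\cite{DMM}]\label{t:dmm}
Let $N\ge3$. There are positive constants $c_1(N,R)$ and $c_2(N)$ such that every open set $\Omega$ with $|\Omega|=|B_1|$ satisfies
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $\Capa_{2,R}(\Omega)-\Capa_{2,R}(B_1)\ge c_1(N,R)|\Omega\Delta B_1|^2$, provided $\Omega\subset B_R$;
\item $\Capa_2(\Omega)-\Capa_2(B_1)\ge c_2(N)\A(\Omega)^2$.
\end{enumerate}
\end{theorem}

Mukoseeva \cite{Muk} extended (B) to all $1<p<N$. Both proofs use the selection principle of \cite{CL,BDV}. They reach the optimal exponent $2$ by compactness and give no value for the constants.

More recently, Guerra, Machado and Ramos \cite{GMR} found a level set argument that proves the sharp quantitative Faber--Krahn inequality with a computable dimensional constant. Goldman, Novaga and Ruffini \cite{GNR} adapted it to the fractional Laplacian, and Wang and Liu \cite{WL} used it to prove the fractional counterpart of (B). These works do not identify the size of the best constants.

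A level set argument relies on the quantitative isoperimetric inequality \cite{FMP08},
\begin{equation}\label{e:qii}
\delta(E):=\frac{P(E)}{P(B_r)}-1\ge c(N)\A(E)^2,\qquad |E|=|B_r|,
\end{equation}
where $P$ is the perimeter. To our knowledge the optimal order of $c(N)$ was not known either. The explicit constant of Figalli, Maggi and Pratelli \cite{FiMP}, which also covers anisotropic perimeters, is of order $N^{-17}$. By contrast, stability estimates with optimal dimensional dependence are available for the Gaussian isoperimetric inequality \cite{BBJ} and for the $L^2$ Sobolev and logarithmic Sobolev inequalities \cite{DEFFL}.

\subsection{Main result}
We determine the best constants in Theorem \ref{t:dmm}, and in its analogues for every $p$, up to factors that depend on no parameter.

\begin{theorem}\label{t:main}
Let $N\ge2$ and let $\Omega\subset\R^N$ be measurable with $|\Omega|=|B_1|$.
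\begin{enumerate}[label=\textup{(\Alph*)}]
\item If $1<p<\infty$, $1<R<\infty$ and $\Omega\subset B_R$, then
\[
D_{p,R}(\Omega)\ge\frac1{4500}\,\frac{p(p-1)}{N^2\,Y_RZ_R}\left(\frac{|\Omega\Delta B_1|}{|B_1|}\right)^2 .
\]
\item If $1<p<N$, then
\[
D_p(\Omega)\ge10^{-18}\,\frac{p(N-p)}{N^2}\,\A(\Omega)^2 .
\]
\end{enumerate}
For every choice of the parameters, \textup{(A)} fails with $3/2$ in place of $1/4500$, and \textup{(B)} fails with $36$ in place of $10^{-18}$.
\end{theorem}

In particular, the best constants in Theorem \ref{t:dmm} satisfy
\[
c_1(N,R)\asymp\frac{N^2}{\omega_N\,(R^N-1)(1-R^{2-N})^2},\qquad c_2(N)\asymp N\omega_N,
\]
with absolute implied constants, for all $N\ge3$ and $R>1$. Part (B) is deduced from its endpoint $p=1$, which gives the optimal order in \eqref{e:qii}.

\begin{theorem}\label{t:iso}
For every $N\ge2$ and every $E\subset\R^N$ of finite perimeter with $0<|E|<\infty$,
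\[
\delta(E)\ge\frac{10^{-16}}{N-1}\,\A(E)^2 .
\]
In every dimension the inequality fails with $9/2$ in place of $10^{-16}$.
\end{theorem}

The numerical factors were chosen to keep the verifications short. We do not determine the exact best constants.

\subsection{Strategy of the proof and structure of the paper}
The proof of Theorem \ref{t:iso} follows the scheme that Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} devised for the Sobolev inequality. A continuous symmetrization reduces the problem to a neighborhood of the optimizers whose size does not depend on $N$. There the perturbation is cut into pieces. The small piece is handled by a spectral gap, and the large piece by the original inequality.

In Section \ref{s:local} we carry out the local analysis for sets, which need not be graphs over the sphere. In a shell of width comparable to $1/N$ around $\partial B_1$ we use a calibration built from a Poisson equation on the sphere. The parts of $E\Delta B_1$ outside this shell are moved to the origin by a radial map that does not increase the tilt of the boundary, and the isoperimetric inequality is applied to their images. What remains is an inequality in one variable, to be used on each ray. In Section \ref{s:global} we remove the smallness assumption by polarization.

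Section \ref{s:level} passes from perimeter to capacity. As in \cite{GMR,GNR,WL}, we follow the asymmetry along the level sets of a competitor. The key estimate is a sharpened form of \cite[Lemma 4.1]{WL}. Section \ref{s:opt} contains the examples that show optimality, and Section \ref{s:proof} completes the proof of Theorem \ref{t:main}.

\section{Stability of the perimeter for sets with small asymmetry}\label{s:local}

Throughout this section
\[
n=N-1,\qquad q=\frac{2N}{n}\in(2,4],
\]
and $\sigma$ is the uniform probability measure on $\partial B_1$. We write $x=r\theta$ with $\theta\in\partial B_1$, and we use $w=r^{n/2}$ as the radial coordinate. Thus
\[
r=w^{q-2},\qquad r^n=w^2,\qquad r^N=w^q,\qquad \frac{dx}{|B_1|}=qw^{q-1}\,dw\,d\sigma .
\]
Let $I=[\frac78,\frac98]$, let $\chi(w)$ be the truncation of $w-1$ to $[-\frac18,\frac18]$, and put $h=\chi/(1+\chi)$. Then $h=1-1/w$ on $I$, $h=-\frac17$ to the left of $I$, and $h=\frac19$ to the right of $I$. We use a truncated version of the asymmetry of \cite{BDV,DMM}.

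\begin{defin}
For $|E|=|B_1|$ we set
\[
\alpha(E)=\inf_{y\in\R^N}\frac1{|B_1|}\int_{E\Delta B_1(y)}\bigl|h\bigl(|x-y|^{n/2}\bigr)\bigr|\,dx .
\]
\end{defin}

\begin{lemma}\label{l:alpha}
Let $|E|=|E'|=|B_1|$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\alpha(E)\ge\A(E)^2/56$.
\item $|\alpha(E)-\alpha(E')|\le|E\Delta E'|/|B_1|$.
\item If $E$ is bounded, the infimum is attained. If it is attained at $y=0$, then
\[
\int_{\partial B_1}\theta\,\Bigl(\int_I1_E\,dw\Bigr)d\sigma=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In $B_1$ we have $|h|=\min\{\frac17,\frac1w-1\}\ge\frac17(1-|x|^N)$, since $1-w^q\le4(1-w)$. The integral of $1-|x|^N$ over a subset of $B_1$ of measure $a|B_1|$ is at least $a^2|B_1|/2$. As $|B_1(y)\setminus E|\ge\frac12\A(E)|B_1|$, this proves (i). Part (ii) follows from $|h|\le1$.

Up to an additive constant, the integral to be minimized is $\int_Eh(|x-y|^{n/2})\,dx$. This is a $C^1$ function of $y$ that takes its maximal value for all large $|y|$, so it has a minimum. Since $h'(w)r^n=1_I(w)$, the identity in (iii) says that its gradient vanishes at the origin.
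\end{proof}

By a \emph{polyhedron} we mean the interior of a finite union of compact convex polytopes. The aim of this section is the following local estimate.

\begin{theorem}\label{t:local}
If $E$ is a polyhedron with $|E|=|B_1|$ and $\alpha(E)\le10^{-14}$, then
\[
n\,\delta(E)\ge\tfrac19\alpha(E).
\]
\end{theorem}

We fix such a polyhedron, translate it so that $y=0$ is optimal, and write $\alpha=\alpha(E)$.

\subsection{The deficit in polar coordinates}
For almost every $\theta$, the ray of direction $\theta$ meets $E$ in a set that, in the coordinate $w$ and up to the origin, has the form
\[
(0,w_1)\cup(w_2,w_3)\cup\dots\cup(w_{2l},w_{2l+1}),\qquad 0\le w_1<w_2<\dots<w_{2l+1}.
\]
Here $w_1=0$ if the ray starts outside $E$. We call $w_i$ an \emph{exit} if $i$ is odd and an \emph{entrance} if $i$ is even. For a function $f$ of $w$ we put
\[
\langle f\rangle=\int\sum_i(-1)^{i+1}f(w_i)\,d\sigma,\qquad [f]=\int\sum_{i\text{ even}}f(w_i)\,d\sigma .
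\]
If $f$ is locally Lipschitz and $f(1)=0$, then on each such ray
\begin{equation}\label{e:ray}
\sum_i(-1)^{i+1}f(w_i)=\int_0^\infty(1_E-1_{B_1})f'\,dw .
\end{equation}
Hence $\langle w^q\rangle=\langle1\rangle=1$, and
\[
\alpha=\langle H\rangle,\qquad\text{where } H(w)=\int_1^wh(s)\,qs^{q-1}\,ds .
\]
Let $\nu$ be the outer normal of $E$. The area formula for the radial projection reads
\begin{equation}\label{e:area}
\frac1{P(B_1)}\int_{\partial E}f\,|\nu\cdot\theta|\,d\Hn=\int\sum_iw_i^2f(w_i,\theta)\,d\sigma .
\end{equation}
For $J\subset[0,\infty)$ we define the \emph{tilt}, an unoriented version of the excess in \cite{FJ}, by
\[
T(J)=\frac1{P(B_1)}\int_{\partial E\cap\{w\in J\}}\bigl(1-|\nu\cdot\theta|\bigr)\,d\Hn .
\]
By \eqref{e:area},
\begin{equation}\label{e:per}
\frac{P(E)}{P(B_1)}=T([0,\infty))+\langle w^2\rangle+2[w^2].
\end{equation}
Combining this with the volume constraint we obtain
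\begin{equation}\label{e:def}
n\,\delta(E)=n\,T([0,\infty))+2n[w^2]-\langle\Phi\rangle,\qquad\Phi(w)=\frac{n^2}{N}(w^q-1)-n(w^2-1).
\end{equation}
We now bound the tilt from below, first in $I$ and then outside $I$.

\subsection{The tilt near the unit sphere}
We denote by $\nabla_\sigma$ and $\Delta_\sigma$ the gradient and the Laplacian of $\partial B_1$.

\begin{lemma}\label{l:green}
For $f\in L^\infty(\partial B_1)$, the equation $\Delta_\sigma\psi=f-\int f\,d\sigma$ has a solution $\psi\in C^1\cap W^{2,2}$, and
\[
\|\nabla_\sigma\psi\|_\infty\le\frac{\pi}{2\sqrt n}\|f\|_\infty .
\]
\end{lemma}

\begin{proof}
Existence and regularity are standard. Let $j(s)=c_n\sin^{n-1}s$ be the probability density on $(0,\pi)$ of the geodesic distance from a fixed point. Up to a constant, $\psi(\theta)=\int G(\dist(\theta,\theta'))f(\theta')\,d\sigma(\theta')$, where the Green function is determined by $j(s)G'(s)=\int_s^\pi j$. Fix a unit tangent vector $\tau$ at $\theta$. The average of $|\tau\cdot\tau'|$ over the unit tangent vectors $\tau'$ at $\theta$ is at most $n^{-1/2}$. Therefore
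\[
|\partial_\tau\psi(\theta)|\le\frac{\|f\|_\infty}{\sqrt n}\int_0^\pi G'j\,ds=\frac{\|f\|_\infty}{\sqrt n}\int_0^\pi s\,j(s)\,ds=\frac{\pi\|f\|_\infty}{2\sqrt n}.\qedhere
\]
\end{proof}

The next lemma uses the same spectral gap as Fuglede \cite{Fug}, but it needs no bound on the slope of $\partial E$. For a different calibration approach to \eqref{e:qii}, see \cite{HL}.

\begin{lemma}\label{l:near}
We have $n\,T(I)\ge\langle4\chi^2\rangle-\frac{11}8[1_I]-81\alpha^2$.
\end{lemma}

\begin{proof}
Put
\[
g(\theta)=\sum_i(-1)^{i+1}\chi(w_i)=\int_I1_E\,dw-\frac18,\qquad\bar g=\int g\,d\sigma,\qquad \Var g=\int(g-\bar g)^2d\sigma,
\]
and solve $\Delta_\sigma\psi=4(g-\bar g)$. By Lemma \ref{l:alpha}(iii), $g-\bar g$ contains only spherical harmonics of degree at least two, whose eigenvalues are at least $2N$. Since $|g|\le\frac18$, this and Lemma \ref{l:green} give
\begin{equation}\label{e:psi}
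\int|\nabla_\sigma\psi|^2d\sigma\le\frac8N\Var g,\qquad\|\nabla_\sigma\psi\|_\infty\le\frac\pi{4\sqrt n}.
\end{equation}

\emph{Step 1: calibration.} In the shell $\{w\in I\}$ consider the field $W=\nabla_\sigma\psi(\theta)/w$. It is orthogonal to $\theta$, and $|W|^2\le1/n$ because $2\pi<7$. Let $\kappa=N/(2n)\le1$. Then
\[
(1-\kappa|W|^2)^2+|W|^2=1-\frac{|W|^2}n+\kappa^2|W|^4\le1,
\]
and the Cauchy--Schwarz inequality yields
\begin{equation}\label{e:calib}
1-|\nu\cdot\theta|\ge W\cdot\nu-\kappa|W|^2|\nu\cdot\theta| .
\end{equation}
The field $W$ has no flux through the boundary of the shell, its divergence is $\Delta_\sigma\psi/(rw)$, and $r^{n-1}dr/w=\frac2n\,dw$. The divergence theorem gives
\[
\frac n{P(B_1)}\int_{\partial E\cap\{w\in I\}}W\cdot\nu\,d\Hn=2\int\Bigl(g+\frac18\Bigr)\Delta_\sigma\psi\,d\sigma=8\Var g .
\]
A ray with $l$ entrances in $I$ has at most $1+2l$ points $w_i$ in $I$. So \eqref{e:area} and \eqref{e:psi} give
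\[
\frac{n\kappa}{P(B_1)}\int_{\partial E\cap\{w\in I\}}|W|^2|\nu\cdot\theta|\,d\Hn\le\frac N2\int|\nabla_\sigma\psi|^2d\sigma+\frac{\pi^2}8[1_I]\le4\Var g+\frac54[1_I].
\]
Integrating \eqref{e:calib}, we conclude that $n\,T(I)\ge4\Var g-\frac54[1_I]$.

\emph{Step 2: the variance.} On a ray with no entrance in $I$ we have $g^2=\sum_i(-1)^{i+1}\chi(w_i)^2$. On any ray this sum is at most $\int|(\chi^2)'|\,dw=\frac1{32}$, by \eqref{e:ray}. Hence
\[
4\int g^2d\sigma\ge\langle4\chi^2\rangle-\tfrac18[1_I].
\]
Next, $|\chi'-w^{q-1}|\le\frac92|h|\,qw^{q-1}$ almost everywhere. Outside $I$ this follows from $|h|\ge\frac19$ and $q\ge2$. In $I$ it follows from $|w^{1-q}-1|\le3(\frac87)^2|w^{-1}-1|$. Since $\bar g=\langle\chi-(w^q-1)/q\rangle$, formula \eqref{e:ray} gives $|\bar g|\le\frac92\alpha$. Thus $4\Var g\ge\langle4\chi^2\rangle-\frac18[1_I]-81\alpha^2$, and the lemma follows.
\end{proof}

\subsection{The tilt away from the unit sphere}
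Put $J_-=(\frac{13}{24},\frac78)$, $J_+=(\frac98,\infty)$, $J=J_-\cup J_+$ and $v=10^{-13}$, and define
\[
z(w)=\begin{cases}\dist(w,I)&\text{if }w\ge\frac{13}{24},\\ \frac13&\text{if }w\le\frac{13}{24},\end{cases}
\qquad\qquad F(z)=n\bigl(v^{-1/N}z^q-z^2\bigr).
\]
The function $z$ is Lipschitz, and $0<z<w$ on $J$.

\begin{lemma}\label{l:far}
We have $n\,T(J)\ge\langle F(z)\rangle-2n[z^21_J]$.
\end{lemma}

\begin{proof}
The map that keeps $\theta$ and replaces $w$ by $z(w)$ is a diffeomorphism on each of the shells $\{w\in J_\pm\}$. Let $G_+$ be the image of $E\cap\{w\in J_+\}$, and let $G_-$ be the image of $\{w\in J_-\}\setminus\overline E$. These are bounded open sets with piecewise smooth boundary away from the origin. Put $z_+=z1_{\{w>1\}}$ and $z_-=z1_{\{w<1\}}$. By \eqref{e:ray}, and since $z<w$ and $|h|\ge\frac19$ on $J$,
\[
\frac{|G_\pm|}{|B_1|}=\langle z_\pm^q\rangle\le9\alpha\le v .
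\]
The isoperimetric inequality therefore gives
\begin{equation}\label{e:Glow}
\frac{P(G_\pm)}{P(B_1)}\ge\langle z_\pm^q\rangle^{1-1/N}\ge v^{-1/N}\langle z_\pm^q\rangle .
\end{equation}

To bound these perimeters from above we apply \eqref{e:per} to $G_\pm$. Let $\beta=z/w\in(0,1)$. Our map stretches the $n$ angular directions by $\beta^{2/n}$ and, as $|z'|=1$, the radial direction by $\beta^{2/n-1}$. A surface element of unit area with $|\nu\cdot\theta|=c$ is thus sent to one of area $\sqrt{\beta^4c^2+\beta^2(1-c^2)}$, over which the integral of $|\nu\cdot\theta|$ is $\beta^2c$. The tilt does not increase, because
\[
\sqrt{\beta^4c^2+\beta^2(1-c^2)}-\beta^2c=\frac{\beta(1-c^2)}{\sqrt{\beta^2c^2+1-c^2}+\beta c}\le1-c .
\]
Apart from the origin, the only boundary points that do not come from $\partial E\cap\{w\in J_\pm\}$ are those of $G_-$ on the sphere $\{w=\frac13\}$. They are exits and carry no tilt. The entrances of $G_\pm$ are the images of the entrances of $E$ in $J_\pm$. For $G_-$ this is because we have both reversed the ray and passed to the complement. Finally, the term $\langle w^2\rangle$ computed for $G_\pm$ is $\iint1_{G_\pm}2w\,dw\,d\sigma$, which equals the term $\langle z_\pm^2\rangle$ computed for $E$. Hence
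\[
\frac{P(G_\pm)}{P(B_1)}\le T(J_\pm)+\langle z_\pm^2\rangle+2[z^21_{J_\pm}].
\]
We compare this with \eqref{e:Glow} and add the two resulting inequalities.
\end{proof}

\subsection{An inequality in one variable}
Set
\[
Q=\Phi+\tfrac18H,\qquad\Psi=4\chi^2+F(z)-Q,\qquad b=2nw^2-2nz^21_J-\tfrac{11}81_I .
\]
Formula \eqref{e:def} and Lemmas \ref{l:near} and \ref{l:far} give
\begin{equation}\label{e:sum}
n\,\delta(E)\ge\langle\Psi\rangle+[b]+\tfrac18\alpha-81\alpha^2 .
\end{equation}

\begin{lemma}\label{l:one}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Psi\ge0$ on $[0,\infty)$.
\item $\Psi(w)\le\Psi(w')+b(w)$ whenever $0\le w'\le w\le1$ or $1\le w\le w'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We keep writing $r=w^{2/n}$.

\emph{Step 1: bounds for $F$ and $Q$.} Since $s^{1/N}-1\ge\frac1N\log s$ and $n/N\ge\frac12$,
\begin{equation}\label{e:F}
F(z)\ge z^2\log\frac{z^2}{\sqrt v}\ge9z^2-e^8\sqrt v\ge9z^2-10^{-3}.
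\end{equation}
Moreover $F(0)=0$, and $F$ first decreases and then increases. Consequently
\begin{equation}\label{e:Fmon}
F(z_1)\le F(z_2)+10^{-3}\qquad\text{for }0\le z_1\le z_2 .
\end{equation}
Next,
\[
\Phi'=2nw(r-1),\qquad\Phi''=2n(r-1)+4r,\qquad H'=qhwr,\qquad|H'|\le4r|w-1| .
\]
In particular $Q\ge Q(1)=0$. On $[0,1]$ we have $\Phi''\le4$ and $|H'|\le\frac47wr$. Also $\Phi(0)=n/N$ and $H(0)\le\frac17$. Thus
\begin{equation}\label{e:Qin}
Q\le\tfrac94(1-w)^2,\qquad Q\le1+\tfrac1{56},\qquad|Q'|\le2nw\qquad\text{on }[0,1].
\end{equation}
For $w\ge1$ we have $r\le w^2$ and $n(r-1)\le w^2-1$, so
\begin{equation}\label{e:Qout}
Q\le\Bigl(\frac{(w+1)^2}2+\frac{w^2}4\Bigr)(w-1)^2\le\frac83(w-1)^2\le0.06\qquad\text{on }[1,\tfrac{23}{20}].
\end{equation}

\emph{Step 2: $\Psi$ is nondecreasing on $[\frac{23}{20},\infty)$.} On this interval $z=w-\frac98\ge\frac1{40}$, so $w\le46z$ and $w-1\le6z$. The number $L=(z/w)^q/v$ is then at least $46^{-4}10^{13}>e^{14}$. Using $NL^{1/N}\ge N+\log L$ we find
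\[
F'(z)=2z\bigl(NrL^{1/N}-n\bigr)\ge2zn(r-1)+30zr .
\]
Since $n(r-1)\le nr\log r\le2r(w-1)$, it follows that
\[
\Psi'\ge30zr-\tfrac94n(r-1)-\tfrac12r(w-1)\ge5r\bigl(6z-(w-1)\bigr)\ge0 .
\]

\emph{Step 3: proof of \textup{(i)}.} On $I$ we have $\Psi=4(w-1)^2-Q\ge0$. Outside $I$ we have $4\chi^2=\frac1{16}$, and we use \eqref{e:F}, \eqref{e:Qin} and \eqref{e:Qout}.
\begin{itemize}
\item On $[\frac98,\frac{23}{20}]$, $\Psi\ge\frac1{16}-10^{-3}-0.06>0$. Step 2 covers larger $w$.
\item On $J_-$, $Q\le\frac94(\frac18+z)^2\le\frac3{64}+9z^2$, so $\Psi\ge\frac1{64}-10^{-3}>0$.
\item On $[0,\frac{13}{24}]$, $z=\frac13$, so $\Psi\ge\frac1{16}+(1-10^{-3})-(1+\frac1{56})>0$.
\end{itemize}

\emph{Step 4: proof of \textup{(ii)}.} If $w\in I$, then $\Psi(w)\le\frac1{16}$ and $b(w)\ge\frac5{32}$, and we use (i). If $w>\frac98$, then $b(w)\ge2$, while Step 2, \eqref{e:Fmon} and \eqref{e:Qout} give $\Psi(w)-\Psi(w')\le10^{-3}+0.06$.

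Finally let $w'\le w<\frac78$. By \eqref{e:Qin}, $Q(w')-Q(w)\le nw^2$. If $w\le\frac{13}{24}$, then $z(w')=z(w)$ and $b(w)=2nw^2$, which proves the claim. If $w\in J_-$, the claim follows from \eqref{e:Fmon} and
\[
b(w)-nw^2=n(w^2-2z^2)\ge\bigl(\tfrac{13}{24}\bigr)^2-\tfrac29>10^{-3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
On each ray, match an entrance $w_{2j}\le1$ with the exit $w_{2j-1}$, and an entrance $w_{2j}>1$ with the exit $w_{2j+1}$. No exit is used twice. We apply Lemma \ref{l:one}(ii) to each pair and Lemma \ref{l:one}(i) to the remaining exit, and obtain $\langle\Psi\rangle+[b]\ge0$. By \eqref{e:sum}, $n\,\delta(E)\ge\frac18\alpha-81\alpha^2\ge\frac19\alpha$.
\end{proof}

\section{Proof of Theorem \ref{t:iso}: Reduction to small asymmetry}\label{s:global}

We symmetrize continuously and stop when the asymmetry reaches the threshold of Theorem \ref{t:local}. This device was used by Christ \cite{Chr} and in \cite{DEFFL}. In our setting polarizations suffice.

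Let $\Pi$ be a half-space and let $E'$ be the reflection of $E$ in $\partial\Pi$. The polarization of $E$ is
\[
E^\Pi=(E\cap E')\cup\bigl((E\cup E')\cap\Pi\bigr).
\]
We use two classical facts, see \cite{BS,VS}. First, $|E^\Pi|=|E|$ and $P(E^\Pi)\le P(E)$. Second, if $|E|=|B_1|$, there are half-spaces $\Pi_j$ such that the sets $E_0=E$, $E_{j+1}=E_j^{\Pi_j}$ converge to $B_1$ in $L^1$. Note also that the polarization of a polyhedron is a polyhedron, up to a null set.

\begin{proof}[Proof of the inequality in Theorem \ref{t:iso}]
By scaling we may assume $|E|=|B_1|$. We claim that
\begin{equation}\label{e:global}
(N-1)\,\delta(E)\ge\tfrac19\min\{\alpha(E),10^{-14}\}.
\end{equation}
This implies the inequality, by Lemma \ref{l:alpha}(i) and $\A\le2$.

A set of finite measure and finite perimeter is an $L^1$ limit of polyhedra whose perimeters converge to its own \cite[Chapter 13]{Mag}. After rescaling these and using Lemma \ref{l:alpha}(ii), we may assume that $E$ is a polyhedron. By Theorem \ref{t:local} we may also assume $\alpha(E)>10^{-14}$.

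Since $\alpha(E_j)\to0$, there is $j$ with $\alpha(E_j)>10^{-14}\ge\alpha(E_{j+1})$. Translate $\Pi_j$ until it contains the bounded set $E_j$. The corresponding polarizations of $E_j$ form an $L^1$-continuous path from $E_{j+1}$ to $E_j$. One of them, say $\widetilde E$, has $\alpha(\widetilde E)=10^{-14}$. Since $\delta(E)\ge\delta(\widetilde E)$, Theorem \ref{t:local} applied to $\widetilde E$ gives \eqref{e:global}.
\end{proof}

The optimality assertion of Theorem \ref{t:iso} is proved in Section \ref{s:opt}.

\section{From perimeter to capacity}\label{s:level}

\subsection{Reduction to polynomial competitors}
We work with competitors rather than capacitary potentials, so no regularity theory is needed. For $1<R<\infty$, we call $u:\overline{B_R}\to\R$ \emph{admissible in $B_R$} if it is a polynomial, is positive in $B_R$, vanishes on $\partial B_R$, and satisfies $|\{u>1\}|=|B_1|$.

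\begin{lemma}\label{l:approx}
Let $\Omega$ be as in Theorem \ref{t:main}, and suppose that its relative or absolute capacity $C$ is finite. There are functions $u_j$, admissible in balls $B_{R_j}$, such that
\[
|\{u_j>1\}\Delta\Omega|\to0,\qquad\limsup_{j\to\infty}\int_{B_{R_j}}|\nabla u_j|^p\,dx\le C .
\]
In the relative case one can take $R_j\to R$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and a compact $K\subset\Omega$ with $|\Omega\setminus K|<\eta$. Take a competitor for $K$ with energy less than $C+\eta$, supported in a ball $B_{R'}$, where $R'=R$ in the relative case. Truncate it to $[0,1]$ and multiply it by $1-s\dist(\cdot,K)$ with $s>0$ small. The result is a Lipschitz function $f\ge0$ with compact support in $B_{R'}$ and energy less than $C+\eta$, such that $f=1$ on $K$ and $f<1$ elsewhere. Choose $\beta\in(0,\eta)$ with $|\{f>1-2\beta\}\setminus K|<\eta$.

By mollification and the Weierstrass theorem, $f/(R'^2-|x|^2)$ is a limit, uniformly and in $W^{1,p}(B_{R'})$, of polynomials that are positive on $\overline{B_{R'}}$. So there is a polynomial $u$, positive in $B_{R'}$ and zero on its boundary, with $|u-f|<\beta$ and energy less than $C+\eta$ in $B_{R'}$. It satisfies $K\subset\{u>1-\beta\}\subset\{f>1-2\beta\}$. Divide $u$ by $1-\beta$ and dilate it to restore the volume. The dilation factor tends to $1$ as $\eta\to0$, and the lemma follows.
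\end{proof}

\subsection{What the deficit controls}
Let $u$ be admissible in $B_R$. Being a nonconstant polynomial, $u$ has finitely many critical values, and its level sets and critical set are null. Hence there is a decreasing homeomorphism $t:[1,R]\to[0,1]$, of class $C^1$ with $t'<0$ outside a finite set, such that
\[
E_\rho=\{u>t(\rho)\}\qquad\text{satisfies}\qquad|E_\rho|=|B_\rho| .
\]
Note that $E_R=B_R$. On $B_R\setminus E_1$ put $\varrho=t^{-1}\circ u$ and $X=|\nabla\varrho|$. By the coarea formula, for all but finitely many $\rho$,
\[
dm_\rho=\frac{d\Hn}{X\,P(B_\rho)}
\]
is a probability measure on the smooth hypersurface $\partial E_\rho$, and $\int X\,dm_\rho=1+\delta(E_\rho)$. Define
\[
M(\rho)=\int X^p\,dm_\rho,\qquad\gamma(\rho)=1-M(\rho)^{-\frac1{p-1}},\qquad\varepsilon(\rho)=\min\Bigl\{1,\int(X-1)_+\,dm_\rho\Bigr\}.
\]
Jensen's inequality gives $M\ge(1+\delta(E_\rho))^p\ge1$, so $0\le\gamma<1$.

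Let $Z=Z_R$ in the relative case and $Z=Z_\infty$ in the absolute case. On $(1,R)$ put
\[
d\mu=Z^{-1}\rho^{-k}\,d\rho,\qquad\xi=Z\rho^k|t'| .
\]
The measure $\mu$ has mass at most one, and $\xi\,d\mu=|t'|\,d\rho$ has mass one. By the coarea formula, the deficit $D$ of $u$ satisfies
\begin{equation}\label{e:energy}
1+D:=\frac1{N\omega_NZ^{1-p}}\int_{B_R\setminus E_1}|\nabla u|^p\,dx=\int\xi^pM\,d\mu .
\end{equation}

\begin{lemma}\label{l:control}
Let $\Gamma=\int\gamma\,d\mu$. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $D\ge(p-1)\Gamma+\frac12p(p-1)\Gamma^2$;
\item $\varepsilon\le\sqrt{5\gamma/p}+5\gamma$;
\item $\int\delta(E_\rho)\,\xi\,d\mu\le D/p$ and $\int\xi\log\xi\,d\mu\le D/(p-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
H\"older's inequality gives $1=(\int\xi\,d\mu)^p\le(1+D)(1-\Gamma)^{p-1}$. Expanding $(1-\Gamma)^{1-p}$ in powers of $\Gamma$ proves (i).

For (ii), let $f(s)=(1+s)^p-ps$. This function is convex on $[-1,\infty)$ and has its minimum at $0$. Hence
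\[
M=p\,\delta(E_\rho)+\int f(X-1)\,dm_\rho\ge\int f\bigl((X-1)_+\bigr)\,dm_\rho\ge f(\varepsilon).
\]
For $0\le s\le\varepsilon$, Bernoulli's inequality $(1+s)^p\ge1+ps$ gives
\[
\frac{f'(s)}{(p-1)f(s)}\ge\frac p{p-1}\,\frac{1-(1+s)^{1-p}}{1+s}\ge\frac{ps}{(1+s)(1+ps)}\ge\frac{ps}{2(1+p\varepsilon)} .
\]
Integrating, we get $\frac{\log M}{p-1}\ge a$, where $a=\frac{p\varepsilon^2}{4(1+p\varepsilon)}\le\frac14$. So $\gamma\ge1-e^{-a}\ge\frac45a$. This means $\varepsilon^2\le5\gamma/p+5\gamma\varepsilon$, which implies (ii).

Finally, (iii) follows from
\[
1+D\ge\Bigl(\int\xi\,(1+\delta(E_\rho))\,d\mu\Bigr)^p\ge1+p\int\delta(E_\rho)\,\xi\,d\mu
\]
and from $D\ge\int(\xi^p-\xi)\,d\mu\ge(p-1)\int\xi\log\xi\,d\mu$.
\end{proof}

\subsection{Propagation of the asymmetry}
Wang and Liu \cite[Lemma 4.1]{WL} bound the rate at which $|E_\rho\Delta B_\rho(y)|$ can decrease, by means of the divergence theorem. We apply the isoperimetric inequality to $E_\rho\cup B_\rho(y)$ instead. This saves a weight $\rho^{N-1}$, which we need for the optimal dependence on $R$.

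\begin{lemma}\label{l:union}
For every $y\in\R^N$ and $\rho\in[1,R]$,
\[
\frac{|E_1\Delta B_1(y)|}{|B_1|}\le\frac{3\rho}2\,\frac{|E_\rho\Delta B_\rho(y)|}{|B_\rho|}+3N\int_1^\rho\varepsilon(s)\,ds .
\]
\end{lemma}

\begin{proof}
Let $U_\rho=E_\rho\cup B_\rho(y)$, and define $\zeta(\rho)\ge0$ by $|U_\rho|=|B_{\rho+\zeta(\rho)}|$. Extend $\varrho$ by $0$ on $E_1$ and by $+\infty$ outside $B_R$, so that $U_\rho=\{x:\min(\varrho(x),|x-y|)<\rho\}$. We apply the coarea formula to $\varrho$ on $\{\varrho<|x-y|\}$, and to $|x-y|$ on the complement of this set. It shows that $|U_\rho|$ is absolutely continuous and that, almost everywhere,
\[
P(B_{\rho+\zeta})(1+\zeta')=\frac{d}{d\rho}|U_\rho|=\int_{\partial E_\rho\setminus\overline{B_\rho(y)}}\frac{d\Hn}X+\Hn\bigl(\partial B_\rho(y)\setminus E_\rho\bigr).
\]
The two sets on the right cover $\partial U_\rho$, and $1/X\ge1-(X-1)_+/X$. So the right-hand side is at least
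\[
P(U_\rho)-P(B_\rho)\int(X-1)_+\,dm_\rho\ge P(B_{\rho+\zeta})\Bigl(1-\int(X-1)_+\,dm_\rho\Bigr).
\]
It is also nonnegative. Therefore $\zeta'\ge-\varepsilon$, and $\zeta(1)\le\zeta(\rho)+\int_1^\rho\varepsilon$.

To conclude, let $a=|E_\rho\Delta B_\rho(y)|/|B_\rho|\in[0,2]$. Then $\zeta=\rho\bigl((1+a/2)^{1/N}-1\bigr)$, and so $\rho a/3\le N\zeta\le\rho a/2$.
\end{proof}

\section{Nearly spherical sets and optimality of the constants}\label{s:opt}

We now prove the optimality assertions of Theorems \ref{t:main} and \ref{t:iso}. Norms on $\partial B_1$ are taken with respect to $\sigma$.

Let $\varphi$ be a nonconstant spherical harmonic with $-\Delta_\sigma\varphi=\lambda\varphi$. Let $c\in C^\infty([1,R])$ satisfy $c(1)=1$ and $c(R)=0$. In the absolute case we take $R=2$. For small $s>0$ the sets
\[
E_\rho^s=\bigl\{r\theta:\ r^N<\rho^N+Ns\rho^{N-1}c(\rho)\varphi(\theta)\bigr\},\qquad1\le\rho\le R,
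\]
have volume $|B_\rho|$, and their boundaries foliate $\overline{B_R}\setminus E_1^s$. Their radial functions are $\rho+sc\varphi+O(s^2)$. Expanding the gradient of the leaf parameter and the area, we get
\[
X=1-sc'\varphi+O(s^2),\qquad\delta(E_\rho^s)=\frac{s^2c^2}{2\rho^2}(\lambda-N+1)\|\varphi\|_2^2+O(s^3).
\]
Moreover $M-1=p\,\delta(E^s_\rho)+\frac12p(p-1)\int(X-1)^2dm_\rho+O(s^3)$.

Put $\Omega_s=E_1^s$. As a competitor we take the function whose value on $\partial E_\rho^s$ is that of the capacitary potential of $B_1$ on $\partial B_\rho$. In the absolute case it coincides with that potential outside $B_2$. The computation \eqref{e:energy}, now with $\xi=1$, bounds the capacitary deficit of $\Omega_s$ by
\begin{equation}\label{e:upper}
\int_1^R(M-1)\,d\mu=\frac{ps^2}2\|\varphi\|_2^2\int_1^R\Bigl((p-1)c'^2+(\lambda-N+1)\frac{c^2}{\rho^2}\Bigr)d\mu+O(s^3).
\end{equation}
We also have
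\[
\frac{|\Omega_s\Delta B_1|}{|B_1|}=Ns\|\varphi\|_1,\qquad\frac{\|\varphi\|_2^2}{\|\varphi\|_1^2}\le\frac{\|\varphi\|_4^4}{\|\varphi\|_2^4},
\]
the second relation by H\"older's inequality.

\medskip\noindent\emph{Relative capacity.} Take $\varphi=\theta_1$, so that $\lambda=N-1$ and $\|\varphi\|_4^4/\|\varphi\|_2^4=\frac{3N}{N+2}<3$. Take $c'=-\rho^k/Y_R$, so that $\int c'^2d\mu=1/(Y_RZ_R)$. For small $s$, \eqref{e:upper} gives
\[
D_{p,R}(\Omega_s)<\frac32\,\frac{p(p-1)}{N^2Y_RZ_R}\left(\frac{|\Omega_s\Delta B_1|}{|B_1|}\right)^2 .
\]

\medskip\noindent\emph{Absolute capacity and perimeter.} Take $\varphi=\theta_1\theta_2$ and $c=2-\rho$. Then $\lambda=2N$ and $\|\varphi\|_4^4/\|\varphi\|_2^4=\frac{9N(N+2)}{(N+4)(N+6)}<9$. For small $s$ the set $\Omega_s$ is convex and symmetric about the origin. By the Brunn--Minkowski inequality, $|\Omega_s\cap B_1(y)|$ is largest at $y=0$, so $\A(\Omega_s)=Ns\|\varphi\|_1$. The last integrand in \eqref{e:upper} is at most $2N$, and
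\[
\mu((1,2))=1-2^{1-k}\le\min\{1,k-1\}\le\frac{2(k-1)}k\le\frac{4(N-p)}N .
\]
Hence, for small $s$,
\[
D_p(\Omega_s)<36\,\frac{p(N-p)}{N^2}\A(\Omega_s)^2 .
\]
Likewise $(N-1)\delta(\Omega_s)=\frac12(N^2-1)s^2\|\varphi\|_2^2+O(s^3)<\frac92\A(\Omega_s)^2$.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

It remains to prove the two lower bounds. By Lemma \ref{l:approx} it suffices to prove them for an admissible function $u$, with $E_1$ in place of $\Omega$ and with the number $D$ of \eqref{e:energy} in place of the deficit. We use the notation of Section \ref{s:level}.

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Relative capacity.} Write $Y=Y_R$ and define $S\ge0$ by
\[
S^2=\frac{N^2YZ}{p(p-1)}\,D .
\]
Since $67^2<4500$, it is enough to show that $|E_1\Delta B_1|\le67S|B_1|$, and we may assume $S\le1$. The Cauchy--Schwarz inequality and Lemma \ref{l:control}(i) give
\begin{equation}\label{e:sqrt}
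N\int_1^R\sqrt{\gamma}\,d\rho\le N\sqrt{YZ\Gamma}\le\sqrt p\,S .
\end{equation}
We claim that $\Lambda:=N\int_1^R\gamma\,d\rho\le4S$. Note that $\Lambda\le NR^kZ\Gamma$. There are three cases.
\begin{itemize}
\item If $p\le2$, the claim follows from $\gamma\le\sqrt\gamma$ and \eqref{e:sqrt}.
\item If $R^k\le e$, we use $Z\le Y$ and the quadratic term in Lemma \ref{l:control}(i). They give $\Lambda\le eN\sqrt{YZ}\,\Gamma\le e\sqrt2\,S\le4S$.
\item If $p>2$ and $R^k>e$, then $R>1+1/k$ and $Y\ge\frac{R^{k+1}}{2(k+1)}\ge\frac{R^k}{2k}$. Since $pk\le2N$,
\[
\Lambda\le\frac{NR^kZD}{p-1}=\frac{pR^k}{NY}S^2\le\frac{2pk}NS^2\le4S .
\]
\end{itemize}
We apply Lemma \ref{l:union} with $y=0$ and $\rho=R$, recalling that $E_R=B_R$. By Lemma \ref{l:control}(ii),
\[
\frac{|E_1\Delta B_1|}{|B_1|}\le3N\int_1^R\varepsilon\,d\rho\le3(\sqrt5+20)S\le67S .
\]

\medskip\noindent\emph{Absolute capacity.} Now $k>1$ and $1/Z=k-1=\frac{N-p}{p-1}$. Define $S\ge0$ by
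\[
S^2=\frac{N^2}{p(N-p)}\,D .
\]
We have to show that $\A(E_1)\le10^9S$, and we may assume $S\le\frac1{10}$.

\emph{Step 1: choice of a level.} Let $\eta=\frac{k-1}{8k}=\frac{N-p}{8(N-1)}\le\frac18$. The set $\{\rho:t(\rho)>1-\eta\}$ has mass $\eta$ for the measure $\xi\,d\mu$. By Lemma \ref{l:control}(iii) it contains some $\rho_0\in(1,R)$ with $\delta(E_{\rho_0})\le D/(p\eta)$. Thus $(N-1)\delta(E_{\rho_0})\le8S^2$, and Theorem \ref{t:iso} gives
\begin{equation}\label{e:good}
\A(E_{\rho_0})\le3\cdot10^8S .
\end{equation}

\emph{Step 2: this level is not far away.} Put $\tau=(k-1)\log\rho_0$. Then $\mu((1,\rho_0))\le\tau$ and $\mu((\rho_0,R))\le e^{-\tau}$. We use $\xi\log\xi\ge-1/e$ on the first interval and $\xi\log\xi\ge(\tau+1)\xi-e^\tau$ on the second. Lemma \ref{l:control}(iii) gives
\[
\frac D{p-1}\ge-\frac\tau e+(\tau+1)\,t(\rho_0)-1\ge\frac\tau2-\eta .
\]
Therefore
\[
\log\rho_0\le\frac1{4k}+\frac{2D}{N-p}\le\frac1{4k}+\frac{2S^2}N ,
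\]
and in particular $\rho_0\le\frac43$.

\emph{Step 3: back to $E_1$.} Let $\rho_1=\min\{\rho_0,e^{1/(4k)}\}$. Since $\varepsilon\le1$, Step 2 gives
\[
N\int_{\rho_1}^{\rho_0}\varepsilon\,d\rho\le N\rho_0\log\frac{\rho_0}{\rho_1}\le3S^2 .
\]
The interval $(1,\rho_1)$ has length at most $\frac13$, and $\rho^k\le\frac43$ on it. By Lemma \ref{l:control}(i),
\[
\int_1^{\rho_1}\gamma\,d\rho\le\frac43Z\Gamma\le\frac{4D}{3(N-p)}=\frac{4pS^2}{3N^2}.
\]
Lemma \ref{l:control}(ii) and the Cauchy--Schwarz inequality now yield
\[
N\int_1^{\rho_1}\varepsilon\,d\rho\le\sqrt{\frac{20}9}\,S+\frac{20p}{3N}S^2\le\frac32S+7S^2 .
\]
Altogether $N\int_1^{\rho_0}\varepsilon\,d\rho\le\frac52S$. We apply Lemma \ref{l:union} with $\rho=\rho_0$, take the infimum over $y$, and use \eqref{e:good}:
\[
\A(E_1)\le2\A(E_{\rho_0})+8S\le10^9S .\qedhere
\]
\end{proof}

\begin{thebibliography}{DEFFL25}

\bibitem[BBJ17]{BBJ}
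M.~Barchiesi, A.~Brancolini, and V.~Julin.
Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality.
{\em Ann. Probab.}, 45:668--697, 2017.

\bibitem[BDPV15]{BDV}
L.~Brasco, G.~De~Philippis, and B.~Velichkov.
Faber--Krahn inequalities in sharp quantitative form.
{\em Duke Math. J.}, 164:1777--1831, 2015.

\bibitem[BS00]{BS}
F.~Brock and A.~Yu. Solynin.
An approach to symmetrization via polarization.
{\em Trans. Amer. Math. Soc.}, 352:1759--1796, 2000.

\bibitem[Chr17]{Chr}
M.~Christ.
A sharpened Riesz--Sobolev inequality.
arXiv:1706.02007, 2017.

\bibitem[CL12]{CL}
M.~Cicalese and G.~P. Leonardi.
A selection principle for the sharp quantitative isoperimetric inequality.
{\em Arch. Ration. Mech. Anal.}, 206:617--643, 2012.

\bibitem[DPMM21]{DMM}
G.~De~Philippis, M.~Marini, and E.~Mukoseeva.
The sharp quantitative isocapacitary inequality.
{\em Rev. Mat. Iberoam.}, 37, 2021. arXiv:1901.11309.

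\bibitem[DEFFL25]{DEFFL}
J.~Dolbeault, M.~J. Esteban, A.~Figalli, R.~L. Frank, and M.~Loss.
Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence.
{\em Camb. J. Math.}, 13, 2025. arXiv:2209.08651.

\bibitem[FiMP10]{FiMP}
A.~Figalli, F.~Maggi, and A.~Pratelli.
A mass transportation approach to quantitative isoperimetric inequalities.
{\em Invent. Math.}, 182:167--211, 2010.

\bibitem[Fug89]{Fug}
B.~Fuglede.
Stability in the isoperimetric problem for convex or nearly spherical domains in $\R^n$.
{\em Trans. Amer. Math. Soc.}, 314:619--638, 1989.

\bibitem[FJ14]{FJ}
N.~Fusco and V.~Julin.
A strong form of the quantitative isoperimetric inequality.
{\em Calc. Var. Partial Differential Equations}, 50:925--937, 2014.

\bibitem[FMP08]{FMP08}
N.~Fusco, F.~Maggi, and A.~Pratelli.
The sharp quantitative isoperimetric inequality.
{\em Ann. of Math.}, 168:941--980, 2008.

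\bibitem[FMP09]{FMP09}
N.~Fusco, F.~Maggi, and A.~Pratelli.
Stability estimates for certain Faber--Krahn, isocapacitary and Cheeger inequalities.
{\em Ann. Sc. Norm. Super. Pisa Cl. Sci.}, 8:51--71, 2009.

\bibitem[GNR26]{GNR}
M.~Goldman, M.~Novaga, and B.~Ruffini.
The fractional Faber--Krahn inequality in sharp quantitative form.
arXiv:2610.40232, 2026.

\bibitem[GMR26]{GMR}
A.~Guerra, J.~M. Machado, and J.~P.~G. Ramos.
On the effective sharp stability of the Faber--Krahn inequality.
arXiv:2609.07772, 2026.

\bibitem[HHW91]{HHW}
R.~R. Hall, W.~K. Hayman, and A.~W. Weitsman.
On asymmetry and capacity.
{\em J. Analyse Math.}, 56:87--123, 1991.

\bibitem[HL26]{HL}
S.~Hensel and T.~Laux.
The quantitative isoperimetric inequality: A calibration argument.
arXiv:2606.17172, 2026.

\bibitem[Mag12]{Mag}
F.~Maggi.
{\em Sets of Finite Perimeter and Geometric Variational Problems}.
Cambridge University Press, 2012.

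\bibitem[Muk23]{Muk}
E.~Mukoseeva.
The sharp quantitative isocapacitary inequality (the case of $p$-capacity).
{\em Adv. Calc. Var.}, 16, 2023. arXiv:2010.04604.

\bibitem[VS06]{VS}
J.~Van~Schaftingen.
Universal approximation of symmetrizations by polarizations.
{\em Proc. Amer. Math. Soc.}, 134:177--186, 2006.

\bibitem[WL26]{WL}
K.~Wang and J.~Liu.
The sharp quantitative fractional isocapacitary inequality.
arXiv:2612.16692, 2026.

\end{thebibliography}

\end{document}
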